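\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\BA}{\mathbb{A}}\newcommand{\BL}{\mathbb{L}}\newcommand{\BN}{\mathbb{N}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\FB}{\mathcal{B}}\newcommand{\FC}{\mathcal{C}}\newcommand{\FM}{\mathcal{M}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\kvar}{KVar}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Cutting quiver varieties into affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every quiver variety with generic parameters, framed or not, is piecewise isomorphic to a disjoint union of affine spaces, whose dimensions are prescribed by the Kac polynomial. In particular the formulas of Hausel--Wyss and of Crawley-Boevey--Van den Bergh hold in the Grothendieck ring of varieties without any localization. The proof is a wall-crossing argument which avoids division and bounds the dimension of every auxiliary variety.
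\end{abstract}

\section{Introduction}

Let $\Gamma=(I,E)$ be a finite quiver, possibly with loops, and let $\alpha\in\BN^I$. For $\theta\in\BZ^I$ and $\lambda\in k^I$ with $\theta\cdot\alpha=0$ and $\lambda\cdot\alpha=0$, the \emph{quiver variety} $\FM_{\theta,\lambda}(\alpha)$ is the moduli space of $\theta$-semistable modules of dimension $\alpha$ over the deformed preprojective algebra $\Pi^\lambda$. The pair $(\theta,\lambda)$ is \emph{generic} if no $0<\beta<\alpha$ is orthogonal to both $\theta$ and $\lambda$. Such pairs exist exactly when $\alpha$ is indivisible. For them $\FM_{\theta,\lambda}(\alpha)$ is empty or smooth of dimension $2d$, where
\[ d=1-\sum_{i\in I}\alpha_i^2+\sum_{e\in E}\alpha_{s(e)}\alpha_{t(e)}.\]
Nakajima's framed varieties $\FM(\mathbf v,\mathbf w)$ \cite{Nak98} are the case $\alpha=(\mathbf v,1)$, for the quiver with one extra vertex joined to $i$ by $w_i$ arrows \cite{CB01}.

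Crawley-Boevey and Van den Bergh \cite{CV} showed that in large characteristic these varieties have $q^dA_\alpha(q)$ points over $\mathbb F_q$. Here $A_\alpha$ is the Kac polynomial, which counts absolutely indecomposable representations of $\Gamma$. In the framed case Hausel \cite{Hau} found a closed formula for the count. Wyss \cite{Wy} lifted it to the ring $\mathscr M$ obtained from the Grothendieck ring $\kvar$ by inverting $\BL=[\BA^1]$ and all $\BL^n-1$. Mozgovoy \cite{Moz} proved, again after localization, that smooth translation quiver varieties have Tate classes. This covers the unframed case, and he notes that Nakajima's methods \cite{Nak01} give Tate classes in the framed one. See \cite{Num} for recent computations for star-shaped quivers.

Two varieties are \emph{piecewise isomorphic} if they can be cut into finitely many locally closed pieces which are isomorphic in pairs. Our main result is the following.

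\begin{thm}\label{main} Let $(\theta,\lambda)$ be generic for $\alpha$ and write $A_\alpha(q)=\sum_j a_jq^j$. Then $\FM_{\theta,\lambda}(\alpha)$ is piecewise isomorphic to the disjoint union, over all $j$, of $a_j$ copies of $\BA^{d+j}$. In particular
\[ [\FM_{\theta,\lambda}(\alpha)]=\BL^dA_\alpha(\BL)\quad\text{in }\kvar.\]
\end{thm}

\begin{cor}\label{cor} The polynomial in $\BL$ which \cite[Theorem 1.1]{Wy} assigns to $\FM(\mathbf v,\mathbf w)$ is its class in $\kvar$. The variety is piecewise isomorphic to the corresponding union of affine spaces, and this remains true for all generic stability and deformation parameters.
\end{cor}

Neither statement is a formal consequence of an identity in $\mathscr M$. By Borisov \cite{Bor} the map $\kvar\to\mathscr M$ is not injective, and varieties with the same class in $\kvar$ need not be piecewise isomorphic. Theorem \ref{main} does not give a paving by affine spaces, since the pieces themselves may be complicated. Mozgovoy's question \cite{Moz} about cell decompositions is not settled here.

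A torus action reduces the theorem to moduli spaces $F$ of graded modules with $\dim F\le d$. We compute $F$ by wall-crossing, which requires a framing, and a framing multiplies $F$ by a projective space. Two framings of coprime ranks let us remove this factor by Euclid's algorithm, at the price of passing through varieties of larger dimension. The main work is to find, on each wall, framings so small that we stay in dimension $2\dim F\le 2d$. In that range cancellation is possible.

The wall-crossing for pairs follows Thaddeus \cite{Tha}, and our framed spaces are versions of the smooth models of Engel--Reineke \cite{ER}. Combining bundles of coprime ranks is an idea from the rationality proofs of King and Schofield \cite{KS,Sch}. Filtering cut-and-paste relations by dimension is the approach of Zakharevich \cite{Zak}.

\medskip\noindent\textit{Conventions:} The field $k$ is algebraically closed of characteristic $0$. Varieties are reduced, separated and of finite type, but may be reducible.

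\section{Piecewise isomorphisms and cancellation}

We write $X\approx Y$ if $X$ and $Y$ are piecewise isomorphic, $X+Y$ for the disjoint union, $XY$ for the product and $\BL$ for $\BA^1$. Thus a polynomial $P\in\BN[\BL]$ is a union of affine spaces. Up to $\approx$, constructible sets and algebraic spaces of finite type are varieties, and constructible bijections are isomorphisms. We will often use that $X\approx Y$ if $X$ and $Y$ map to a variety $B$ and have piecewise isomorphic fibres over every scheme point of $B$. This follows by spreading out and noetherian induction.

\begin{lemma}\label{cancel} Let $X+Z\approx Y+Z$, where $Y$ has dimension $D$ and contains a copy of $\BA^D$. If $\dim Z<D$ or $Z=\BA^D$, then $X\approx Y$.
\end{lemma}
\begin{proof} Let $\dim Z<D$. Some dense open $U\subset\BA^D\subset Y$ is the image of a piece of $X$. Hence $X\approx X'+U$, $Y\approx Y'+U$ and $X'+Z\approx Y'+Z$. It suffices to embed $Z$ piecewise into $U$. A component of $Z$ is birational to a subvariety of $\BA^D$, and a general translate of this subvariety meets $U$. We remove that translate from $U$ and continue by noetherian induction on $Z$.

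Let $Z=\BA^D$. Suppose that the generic points of the two copies of $Z$ correspond. We get isomorphic open sets $U_1,U_2\subset Z$ whose complements satisfy $X+C_1\approx Y+C_2$. Since
\[\BA^D+C_2\approx U_1+C_1+C_2\approx \BA^D+C_1,\]
we have $X+C_1\approx Y+C_1$, and the first case applies. Otherwise there is a dense open $U\subset Z$ whose left copy goes to $Y$ and whose right copy comes from $X$. With $C=Z\setminus U$ we get $X\approx X'+U$, $Y\approx Y'+U$ and $X'+C\approx Y'+C$. So $X+C\approx Y+C$, and the first case applies again.
\end{proof}

Each variety $X$ below comes with a \emph{nominal dimension} $e(X)\ge\dim X$. Nominal dimensions add in products, and $e(\BL)=1$.

\begin{defn} We write $X\sim_DY$ if $X+Z\approx Y+Z$ for some $Z$ with $\dim Z<D$. A variety $X$ \emph{has level $D$} if $X+R\sim_DP$ for some $P,R\in\BN[\BL]$ of degree at most $D$. It is \emph{$D$-tame} if it is empty, or if $e(X)\le D$ and $\BL^jX$ has level $D$ for all $0\le j\le D-e(X)$.
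\end{defn}

Having level $D$ is invariant under $\sim_D$. If two of $X$, $Y$ and $X+Y$ have level $D$, then so does the third. If $X$ has level $D$, then $X$ and $\BL X$ have level $D+1$, so a $D$-tame variety is $(D+1)$-tame.

\begin{lemma}\label{prod} If $X$ is $D$-tame and $Y$ is $(D-e(X))$-tame, then $XY$ is $D$-tame.
\end{lemma}
\begin{proof} Multiply a relation $\BL^jY+R\sim_{D-e(X)}P$ by $X$. Both $RX$ and $PX$ have level $D$.
\end{proof}

Put $[r]_m=1+\BL^m+\dots+\BL^{(r-1)m}$.

\begin{lemma}\label{euclid} Let $r_1,\dots,r_s$ be positive integers with greatest common divisor $1$, and let $N+1\ge m(r_1+r_i-2)$ for all $i\geq 2$. Then the polynomials of degree at most $N$ are spanned over $\BZ$ by those $\BL^j[r_i]_m$ which have degree at most $N$.
\end{lemma}
\begin{proof} Separating exponents modulo $m$, we may assume $m=1$. By Euclid's algorithm the $[r_i]_1$ generate the unit ideal of $\BZ[\BL]$. Since $[r_1]_1$ is monic, any polynomial can be written as $\sum A_i[r_i]_1$ with $\deg A_i\le r_1-2$ for $i\ge2$. These terms have degree at most $N$. If the polynomial has degree at most $N$, then so does the first term.
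\end{proof}

\section{Motives of framed objects}\label{framed}

Let $\FC$ be a full subcategory of the finite-dimensional representations of a quiver with relations, closed under kernels, cokernels and extensions. We assume that it is defined by constructible conditions, so that it makes sense over any field $K\supset k$. Each object has a \emph{class} in a lattice $\Lambda$. The class is additive, constructible in families, and determines the dimension vector linearly. We write $|v|$ for the total dimension, and we require two properties.
\begin{itemize}
\item[(H1)] The functor $\Ext^1$ is right exact in both variables, and $\dim\Hom-\dim\Ext^1$ is given by a bilinear form $\chi$ on $\Lambda$.
\item[(H2)] The class of a simple object $c$ over $K$ is divisible in $\Lambda$ by $\dim_K\End(c)$.
\end{itemize}
The opposite category $\FC^{op}$ has the same properties. We put $n(v)=-\chi(v,v)$. By (H1) the stack of objects of class $v$ has dimension at most $n(v)$.

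A \emph{weight} is a linear form $\omega:\Lambda\to\BZ$ which is non-negative on objects. Having the same geometric composition factors is a constructible equivalence relation on the objects of class $v$, so it has a constructible quotient $B(v)$. Let $p\in B(v)(K)$, and consider the objects over extensions of $K$ whose geometric composition factors occur in $p$. A \emph{fibre functor} of weight $\omega$ at $p$ is an exact functor $F$ from these objects to vector spaces which commutes with field extensions and satisfies $\dim F(V)=\omega(V)$.

\begin{lemma}\label{fibre} Fibre functors of weight $\omega$ at $p$ exist. For each $\ell$ there is an object $P$ over $K$ such that all of them are isomorphic to $\Hom(P,-)$ on objects of Loewy length at most $\ell$.
\end{lemma}
\begin{proof} Let $c_1,\dots,c_s$ be the simple objects over $K$ whose geometric factors occur in $p$. Among the objects with these factors and Loewy length at most $\ell$, each $c_i$ has a projective cover $P_i$. It is built by iterated universal extensions, which commute with field extensions. By (H2) we can form
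\[P=\bigoplus_i P_i^{\,\omega(c_i)/\dim\End(c_i)}.\]
Letting $\ell$ grow, the functors $\Hom(P,-)$ define a fibre functor. For any fibre functor $F$, choose bases of the $F(c_i)$ over $\End(c_i)$ and lift them to an element of $F(P)$. The resulting map $\Hom(P,-)\to F$ is bijective on semisimple objects, hence on all objects by exactness.
\end{proof}

The conditions characterizing $P$ are constructible. After cutting $B(v)$ into pieces we can therefore choose $P$ in a family, and then $F(V)$ is defined for all $V$ of class $v$. A \emph{pair} is an object $V$ together with a vector $s\in F(V)$. A constructible set of pairs without non-trivial automorphisms has a moduli space, to which we give the nominal dimension $n(v)+\omega(v)$. By Lemma \ref{fibre} this space does not change, up to $\approx$, if $F$ is replaced by another family of fibre functors of weight $\omega$, even by one that depends on further parameters.

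\begin{defn} We denote by $H_\omega(v)$ the moduli space of pairs in which $s$ \emph{generates} $V$, that is, $s\notin F(V')$ for every proper subobject $V'$. We denote by $H^\vee_\omega(v)$ the same space for $\FC^{op}$. It parametrizes objects $V$ with a form $\xi\in F(V)^*$ which \emph{cogenerates} $V$, that is, does not vanish on $F(V')$ for any subobject $V'\neq0$.
\end{defn}

Let $Y_0(v)$ be the space of triples $(V,s,\xi)$ where $s$ generates and $\xi$ cogenerates $V$. Let $Y_1(v)$ be the subspace where $\xi(s)=1$. We put $e(Y_i(v))=n(v)+2\omega(v)-i$.

A \emph{slope} is a function $\mu(v)=\phi(v)/|v|$ with $\phi$ real and linear. An object is semistable if no subobject has larger slope. The semistable objects of slope $t$ form a category $\FC_t$, with classes in the sublattice of slope $t$, and we write $H^t_\omega$ and $H^{t\vee}_\omega$ for its moduli spaces. It satisfies (H1). It also satisfies (H2): if $c$ is simple in $\FC_t$, then $F(c)$ is a vector space over $\End(c)$, and every linear form on $\Lambda$ is a difference of two forms that are non-negative on the factors of $c$.

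Let $X^{t0}(v)$ be the space of pairs such that
\begin{itemize}
\item[(a)] all non-zero subobjects of $V$ have slope $<t$,
\item[(b)] all non-zero quotients of $V$ which kill $s$ have slope $>t$.
\end{itemize}
Define $X^{t+}(v)$ by allowing equality in (a), and $X^{t-}(v)$ by allowing equality in (b). These pairs have no non-trivial automorphism $g$, because the image of $g-1$ is both a subobject and a quotient killing $s$.

\begin{lemma}\label{dec} With all sums taken over $v'+v''=v$ we have
\begin{align}
H_{\omega+\omega'}(v)&\approx\sum\BL^{\omega'(v')-\chi(v'',v')}H_\omega(v')\,H_{\omega'}(v''),\label{sum}\\
\BL^{\omega(v)-i}H_\omega(v)&\approx\sum Y_i(v')\,H_{\omega-\chi(v',\cdot)}(v'')\qquad(i=0,1,\ \omega(v)\ge i),\label{dual}\\
X^{t+}(v)&\approx\sum X^{t0}(v')\,H^t_{\omega-\chi(v',\cdot)}(v''),\label{plus}\\
X^{t-}(v)&\approx\sum X^{t0}(v')\,H^{t\vee}_{-\chi(\cdot,v')}(v'').\label{minus}
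\end{align}
Terms with an empty factor are omitted. If $Y_i(v')$, respectively $X^{t0}(v')$, is non-empty, then the subscripts next to it are weights on $\FC$, respectively $\FC_t$. No term has larger nominal dimension than the left-hand side.
\end{lemma}
\begin{proof} For a pair $\mathbf V'=(V',s)$ and an object $N$, let $\Hom(\mathbf V',N)$ be the space of maps $V'\to N$ killing $s$. Let $\Ext^1(\mathbf V',N)$ classify extensions of $V'$ by $N$ together with a lift of $s$. There is an exact sequence
\[0\to\Hom(\mathbf V',N)\to\Hom(V',N)\to F(N)\to\Ext^1(\mathbf V',N)\to\Ext^1(V',N)\to0.\]
Hence on a subcategory where $\Hom(\mathbf V',-)$ vanishes, $\Ext^1(\mathbf V',-)$ is a fibre functor of weight $\omega-\chi(v',\cdot)$. This applies to $\FC$ if $s$ generates $V'$, and to $\FC_t$ if $\mathbf V'\in X^{t0}$.

For (\ref{sum}) we use a direct sum of two fibre functors, so the vector has two components $s,s'$. Let $V'$ be the subobject generated by $s$. Then $s'$ generates $V''=V/V'$, and the fibre over these two pairs is the vector space $\Ext^1((V'',s'),V')$.

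The left side of (\ref{dual}) parametrizes triples $(V,s,\xi)$ with $s$ generating, and with $\xi(s)=1$ if $i=1$. Let $N$ be the largest subobject on which $\xi$ vanishes. Then $V'=V/N$ gives a point of $Y_i(v')$. The vector $s$ generates $V$ exactly if it generates $V'$ and the class in $\Ext^1(\mathbf V',N)$ generates $N$.

For (\ref{plus}) let $N$ be the largest subobject of slope $t$, or $0$ if there is none. Then $N\in\FC_t$, and the quotient pair $\mathbf V'$ lies in $X^{t0}$. Conversely, an extension of such a $\mathbf V'$ by $N\in\FC_t$ satisfies (b) exactly if it does not split after pushing out to any non-zero quotient of $N$ in $\FC_t$. This says that its class generates $N$.

For (\ref{minus}) let $N$ be the largest quotient of slope $t$ which kills $s$. Its kernel $V'$ gives a point of $X^{t0}$. On $\FC_t$ we have $\Hom(-,V')=0$, so $\Ext^1(-,V')$ is exact, of dimension $-\chi(\cdot,v')$. Condition (a) says that the extension does not split over any non-zero subobject of $N$ in $\FC_t$, that is, its class cogenerates $N$.

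In the four formulas the nominal dimension drops by
\begin{equation}\label{drop}\omega(v'')-\chi(v',v''),\quad \omega(v'')-\chi(v'',v'),\quad -\chi(v'',v'),\quad \omega(v'')-\chi(v',v'')\end{equation}
respectively. Each of these numbers is the dimension of an $\Ext^1$ space as above, for $\FC$ or for $\FC^{op}$.
\end{proof}

Now fix $v$ and let $\mu$ be \emph{generic}, meaning that non-proportional classes among the finitely many involved have different slopes. For $v=m\beta$ with $\beta$ primitive, we write $H^\mu(v)$ and $H^{\mu\vee}(v)$ for the spaces attached to $\FC_{\mu(v)}$ and the weight with value $1$ on $\beta$. Their nominal dimension is $n(v)+m$.

A \emph{monomial} of class $v$ is a product of spaces $H^\mu(v_i)$ and $H^{\mu\vee}(v_i)$ with $v_i\neq0$ and $\sum v_i=v$. We say that $X$ is \emph{expressible} if $X+A\approx A'$, where $A$ and $A'$ are sums of terms $\BL^jM$, with $M$ a monomial of class $v$ and $j+e(M)\le e(X)$. We write $X\equiv_eY$ if $X+A\approx Y+A'$, where now each $M$ has at least two factors and $j+e(M)\le e$.

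\begin{prop}\label{key} Let $r=\omega(\beta)$, $R=rm$ and $e=n(v)+R$. All spaces in Lemma \ref{dec} are expressible, and:
\begin{enumerate}
\item[(i)] $H_\omega(v)\equiv_e[r]_m\,H^\mu(v)$.
\item[(ii)] If $R\ge1$, then $\BL^RH_\omega(v)\equiv_{e+R}H_\omega(v)+Y_0(v)$ and $\BL^{R-1}H_\omega(v)\equiv_{e+R-1}Y_1(v)$. The same relations hold for $H^\vee_\omega(v)$, with the same $Y_i(v)$.
\end{enumerate}
\end{prop}
\begin{proof} We argue by induction on $|v|$, for $\FC$ and $\FC^{op}$ together. In each formula of Lemma \ref{dec} the terms with $v',v''\ne0$ are then products of two expressible varieties. Repeated use of (\ref{sum}) in $\FC_{\mu(v)}$ gives $H^{\mu(v)}_\omega(v)\equiv_e[r]_mH^\mu(v)$.

By (\ref{plus}) and (\ref{minus}) we have $X^{t+}(v)\equiv_eX^{t0}(v)\equiv_eX^{t-}(v)$ for $t\ne\mu(v)$. For $t=\mu(v)$ the space $X^{t+}(v)$ has the additional summand $H^t_\omega(v)$, while the corresponding term of (\ref{minus}) has weight $0$ and is empty. The spaces change at only finitely many $t$. They are empty for $t\ll0$ and equal to $H_\omega(v)$ for $t\gg0$. This gives (i). Part (ii) is (\ref{dual}) for $\FC$ and for $\FC^{op}$, as $Y_0(0)$ is a point and $Y_1(0)$ is empty. These relations also show that all spaces of class $v$ are expressible.
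\end{proof}

\section{Quiver varieties and graded modules}

We first remove the deformation parameter. The argument refines those in Nakajima's appendix to \cite{CV} and in \cite{Wy}.

\begin{lemma}\label{deform} If $(\theta,0)$ is generic and $\lambda\cdot\alpha=0$, then $\FM_{\theta,\lambda}(\alpha)\approx\FM_{\theta,0}(\alpha)$.
\end{lemma}
\begin{proof} Let $\lambda\neq0$, and let $f:\mathcal N\to\BA^1$ be the smooth family with fibres $\FM_{\theta,c\lambda}(\alpha)$, see \cite[\S2.1]{CV}. Let $\mathbb G_m$ scale the reversed arrows of the double quiver. Then $f$ has weight $1$. All limits at $0$ exist, because $\mathcal N$ is projective over an affine variety with non-negatively graded coordinate ring. By \cite[Theorem 4.1]{BB}, $\mathcal N$ is a union of bundles over the fixed components, whose fibres are affine spaces with a linear action of positive weights. On such a fibre $f$ is homogeneous of weight $1$, hence linear, and it is non-zero because $f$ is smooth. So $f^{-1}(0)$ and $f^{-1}(1)$ have isomorphic fibres over the fixed locus.
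\end{proof}

A \emph{graded module} is a finite-dimensional $\Pi^0$-module $V=\bigoplus_{x\in I\times\BZ}V_x$ on which all arrows have degree $1$. For $x=(i,a)$ we put $x^+=(i,a+2)$, and we define the shift $\tau V$ by $(\tau V)_{x^+}=V_x$. For two graded modules there is a complex
\[\bigoplus_x\Hom(V_x,V'_x)\to\bigoplus_{h,a}\Hom(V_{s(h),a},V'_{t(h),a+1})\to\bigoplus_x\Hom(V_x,V'_{x^+}),\]
where $h$ runs over the arrows of the double quiver. It is exact in $V$ and in $V'$, and its cohomology groups are $\Hom(V,V')$, $\Ext^1(V,V')$ and $\Hom(V',\tau V)^*$, see \cite[Lemma 1]{CB00} and \cite{Moz}. Its Euler characteristic is a bilinear form $\chi$ in the graded dimension vectors.

Let $\Theta$ be the convex cone of functions $\theta:I\times\BZ\to\mathbb R$ with $\theta_{x^+}>\theta_x$ for all $x$. A graded module $V$ is $\theta$-semistable if $\theta(V)=0$ and $\theta(U)\ge0$ for all graded submodules $U$. Given a graded dimension vector $u$ with $\theta(u)=0$, let $\FC_\theta(u)$ be the category of semistable modules whose stable factors have dimension vector at most $u$. As $\Lambda$ we take the saturation of the lattice spanned by the $0\le v\le u$ with $\theta(v)=0$.

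\begin{lemma} For $\theta\in\Theta$ the category $\FC_\theta(u)$ satisfies (H1) and (H2).
\end{lemma}
\begin{proof} Let $V$ and $V'$ be semistable. The image of a non-zero map $V'\to\tau V$ is $\tau U$ for some submodule $U\subset V$. Then $\theta(\tau U)>\theta(U)\ge0$, which is impossible for a quotient of $V'$. So the last cohomology group vanishes, and (H1) follows. For (H2), note that each $c_x$ is a vector space over $\End(c)$.
\end{proof}

We call $\theta$ \emph{generic for $u$} if $\Lambda$ has rank one. We then write $H^\theta(u)$ and $H^{\theta\vee}(u)$ for the spaces of weight $1$ on the positive generator of $\Lambda$. If $u$ is primitive, both are the moduli space of stable modules. Passing to dual modules and reversing degrees turns $\FC_\theta(u)^{op}$ into a category of the same kind.

\begin{prop}\label{bb} Let $(\theta,0)$ be generic for $\alpha$. Then $\FM_{\theta,0}(\alpha)\approx\sum_u\BL^{c(u)}F(u)$, where $u$ runs over finitely many primitive graded dimension vectors. Each $F(u)$ is smooth, projective and piecewise isomorphic to $H^{\theta'}(u)$ for a generic $\theta'\in\Theta$. Moreover
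\[n(u)+1\le d\qquad\text{and}\qquad c(u)+n(u)+1\le2d.\]
\end{prop}
\begin{proof} Let $\mathbb G_m$ scale all arrows. Limits exist and the fixed locus is projective \cite[\S2.4]{CV}. A fixed module has a grading, unique up to shift. Let $F(u)$ be the part of the fixed locus with graded dimension vector $u$, normalized to start in degree $0$. As $u$ lifts $\alpha$, it is primitive. Harder--Narasimhan filtrations are unique, so a graded module is $\theta$-stable if and only if it is stable as a graded module for the pull-back of $\theta$. This pull-back vanishes on no $0<v<u$. We may therefore move it slightly into $\Theta\cap u^\perp$.

The tangent space at $V\in F(u)$ is the middle cohomology of the ungraded version of the complex above, whose outer cohomology groups are one-dimensional. So its character depends only on $u$, and its part of weight $0$ has dimension $n(u)+1$. The symplectic form pairs this part with a different weight space, whence $n(u)+1\le d$. Now apply \cite[Theorem 4.1]{BB}.
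\end{proof}

\section{The main computation}

For $u=m\beta$ with $\beta$ primitive we put
\[D(u)=\begin{cases}2n(u)+2&\text{if }n(u)>0,\\ n(u)+m&\text{if }n(u)\le0.\end{cases}\]
Theorem \ref{main} will follow quickly from the next result.

\begin{thm}\label{tame} If $\theta\in\Theta$ is generic for $u$, then $H^\theta(u)$ and $H^{\theta\vee}(u)$ are $D(u)$-tame.
\end{thm}

We prove this by induction on $|u|$, for all quivers at once. We write $n=n(u)$ and $D=D(u)$, and ``tame'' means $D$-tame. Note that $n\ge m^2$ if $n>0$.

Non-isomorphic simple objects satisfy $\chi(c,c')\le0$, and $\chi(c,c)\le1$. We call $c$ \emph{real} if $\chi(c,c)=1$. If $n<0$, then $\FC_\theta(u)$ has at most one simple object, which is real of class $\beta$. Both spaces are then a point or empty, and they are empty for $m>1$. From now on $n\ge0$.

For a monomial $M$ with factors of classes $v_i$ we put $\nu(M)=\sum_i\max(n(v_i),0)$.

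\begin{lemma}\label{mono} Let $M$ be a product of spaces as in Theorem \ref{tame}, with $|v_i|<|u|$ and $\nu(M)\le n$. Then $\BL^jM$ has level $D$ whenever $j+e(M)\le D$.
\end{lemma}
\begin{proof} By induction the $i$-th factor is $D(v_i)$-tame. We multiply the factors one at a time using Lemma \ref{prod}, starting with those for which $n(v_i)>0$. These have nominal dimension at most $2n(v_i)$, so $\nu(M)\le n$ gives the required inequality. For the others $D(v_i)$ equals the nominal dimension, and $e(M)\le D$ suffices.
\end{proof}

\begin{lemma}\label{swap} If $n>0$, then $H=H^\theta(u)$ is tame if and only if $H^\vee=H^{\theta\vee}(u)$ is.
\end{lemma}
\begin{proof} Let $H$ be tame. We use Proposition \ref{key}(ii) for $\FC_\theta(u)$ with $R=m$. All monomials have $\nu\le n$, so Lemma \ref{mono} applies to them. The relations involving $Y_1$ show that $\BL^jH^\vee$ has level $D$ for $m-1\le j\le D-n-m$. For $j\le m-2$ we have $j+n+2m\le D$, since $3m-4\le m^2$. The relations involving $Y_0$ now show that $\BL^jY_0$, and then $\BL^jH^\vee$, have level $D$. The converse is dual.
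\end{proof}

Since $n\geq0$, the support of $u$ meets at least two orbits of $x\mapsto x^+$. Let $x$ be a vertex of maximal degree in the support. Adding constants along two orbits, we find a generic $\theta'\in\Theta\cap u^\perp$ with $\theta'_x<0$. There are no $\theta'$-semistable modules of class $u$, because $V_x$ is a submodule. We join $\theta'$ to $\theta$ by a general segment. It crosses finitely many walls, and at each of them $\Lambda$ has rank two. It remains to see that the theorem survives one such crossing.

So let $\FB=\FC_{\theta_0}(u)$ be the category on a wall. We may assume that it has an object of class $u$. Let $\rho:\Lambda\to\BZ$ be a primitive form with $\rho(\beta)=0$. The two adjacent chambers correspond to the generic slopes $\pm\rho(v)/|v|$ on $\FB$, and we denote the spaces of class $u$ on the two sides by $H^\pm$ and $H^{\pm\vee}$. For $v\le u$, semistability for either slope is semistability for a point of $\Theta$ close to $\theta_0$ and generic for $v$. Hence the induction hypothesis applies to the factors of all monomials of class $u$ with at least two factors.

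We call one or two weights of $\FB$ \emph{small} in the following cases. A single weight is small if its value on $\beta$ is $1$. Two weights are small if $n>0$ and their values $r_1,r_2$ on $\beta$ are positive, coprime and satisfy
\begin{equation}\label{small} m(r_1+r_2-1)\le n+3.\end{equation}

\begin{lemma}\label{crit} Suppose that there are small weights, and that for these weights and both slopes all monomials in Proposition \ref{key}(i) satisfy $\nu(M)\le n$. Then $H^+$ is tame if and only if $H^-$ is.
\end{lemma}
\begin{proof} Proposition \ref{key}(i) compares both $[r_i]_mH^+$ and $[r_i]_mH^-$ with the same space $H_{\omega_i}(u)$ of $\FB$. Let $H^-$ be tame and put $N=D-n-m$. By Lemma \ref{mono}, $\BL^j[r_i]_mH^+$ has level $D$ whenever $\BL^j[r_i]_m$ has degree at most $N$. Condition (\ref{small}) is the hypothesis of Lemma \ref{euclid}. Hence $\BL^jH^+$ has level $D$ for all $j\le N$.
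\end{proof}

\begin{lemma}\label{hodge} If $n>0$ and $\chi(u,c)+\chi(c,u)\le0$ for all simple $c\in\FB$, then $\nu(M)\le n$ for every non-empty monomial of class $u$.
\end{lemma}
\begin{proof} If no simple object is real, then $\chi\le0$ on all pairs of objects and the claim is clear. Otherwise the binary quadratic form $n(\cdot)$ is indefinite. The numbers $b_i=-\chi(u,v_i)-\chi(v_i,u)$ are non-negative and add up to $2n$. The reversed Cauchy--Schwarz inequality gives $n(v_i)\le b_i^2/4n$. Hence $\nu(M)\le(\sum b_i)^2/4n=n$.
\end{proof}

We also need an elementary fact about fractions.

\begin{lemma}\label{farey} Let $g\ge1$ and $s$ be integers. Let $\mathcal R$ be the set of $r\ge1$ such that the interval $J=[s/g,(s+1)/g]$ contains an element of $\frac1r\BZ$. Then $\mathcal R$ contains all $r\ge g$. It also contains either $1$, or two coprime numbers with sum at most $g+4$.
\end{lemma}
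\begin{proof} We have $r\in\mathcal R$ if and only if the least non-negative residue of $-rs$ modulo $g$ is at most $r$. This gives the first claim. It also shows that $r$ or $g-r$ lies in $\mathcal R$ for $0<r<g$. Hence $x=\min\mathcal R\le(g+1)/2$.

Let $x\ge2$ and $p/x\in J$. This fraction is reduced, and on one side of it $J$ has length at least $1/2g$. For all $y>0$ in a suitable invertible residue class modulo $x$, there is a fraction with denominator $y$ on that side at distance $1/xy$. It lies in $J$ once $y\ge2g/x$. So we find $y\in\mathcal R$ coprime to $x$ with $x+y<2x+2g/x$. The right-hand side is convex in $x$ and less than $g+5$ at $x=2$ and at $x=(g+1)/2$.
\end{proof}

The next three lemmas treat the possible walls. We call the wall \emph{negative} if $\chi(u,c)\le0$ and $\chi(c,u)\le0$ for all simple $c\in\FB$. A negative wall is \emph{degenerate} if $n>0$ and $\chi|_\Lambda$ is symmetric of rank one.

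\begin{lemma}\label{wallA} On a negative wall which is not degenerate, $H^+$ is tame if and only if $H^-$ is.
\end{lemma}
\begin{proof} Let $n=0$. Then $\chi(u,c)=\chi(c,u)=0$ for every factor $c$ of an object of class $u$. If all these factors have $\rho(c)=0$, then $H^+=H^-$. Otherwise they span $\Lambda\otimes\mathbb Q$, and $\rho$ takes both signs on them. It follows that $\chi=\kappa\,\rho\otimes\rho$ with $\kappa\ge0$.

If $\kappa=0$, distinct simple objects have no extensions, and again $H^+=H^-$. If $\kappa>0$, there are exactly two simple objects $S,T$ with $\rho\neq0$. They are real, and $\rho(S)=-\rho(T)=\pm1$. Thus $\beta,S$ is a basis of $\Lambda$, and $S+T$ is a positive multiple of $\beta$. The form with $\omega(\beta)=1$ and $\omega(S)=0$ is a small weight. As $n(\cdot)\le0$ on $\Lambda$, Lemma \ref{crit} applies.

Let $n>0$ and $g=n(\beta)$. The form $\omega=-\chi(\beta,\cdot)$ is a weight with $\omega(\beta)=g$. We claim that $\omega+\rho$ or $\omega-\rho$ is a weight. The weight $-\chi(\cdot,\beta)$ differs from $\omega$ by an integer multiple of $\rho$, so the claim follows by convexity unless $\chi$ is symmetric. In the symmetric case
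\[-g\,\chi(v,v')=\omega(v)\omega(v')-\Delta\,\rho(v)\rho(v'),\]
where $-\Delta\neq0$ is the determinant of $\chi$ on $\Lambda$. If the claim fails, there are simple objects $c_\pm$ with $0\le\omega(c_\pm)<\pm\rho(c_\pm)$. For $\Delta<0$ this gives $\chi(c_+,c_-)>0$, which is impossible. For $\Delta>0$ both objects are real. Put $f=-\chi(c_+,c_-)$, and let $i$ be the index in $\Lambda$ of the lattice they span. Then $f^2-1=\Delta i^2$, so $f-1\ge i$. Write $\beta=l_+c_++l_-c_-$ with $l_\pm>0$. We obtain
\[\omega(c_+)+\omega(c_-)=(f-1)(l_++l_-)\ge i(l_++l_-)=\rho(c_+)-\rho(c_-).\]
This contradiction proves the claim.

After changing the sign of $\rho$, every integral form in the cone spanned by $\omega$ and $\omega+\rho$ is a weight. The non-zero values of these forms on $\beta$ make up a set $\mathcal R$ as in Lemma \ref{farey}. For $m=1$ that lemma provides small weights. For $m\ge2$ the values $g$ and $g+1$ satisfy (\ref{small}). We conclude by Lemmas \ref{crit} and \ref{hodge}.
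\end{proof}

On a degenerate wall there may be no small weights. We create them by refining the lattice. The resulting spaces are not known to be tame, so we only compare them with their counterparts for the opposite category.

\begin{lemma}\label{wallB} On a degenerate wall, $\BL^jH^+\sim_D\BL^jH^{-\vee}$ for $0\le j\le D-n-m$. In particular $H^+$ is tame if $H^{-\vee}$ is.
\end{lemma}
\begin{proof} We have $\chi=-\kappa\,\omega_0\otimes\omega_0$ with an integer $\kappa\ge1$ and a weight $\omega_0$. Simple objects with $\omega_0=0$ have no extensions with other simple objects and are not of slope $0$. They occur on neither side, and we discard them.

Let $\Lambda'$ have one basis vector $\epsilon_\sigma$ for each dimension vector $\sigma$ of a simple object, and give that object the class $\gcd(\sigma)\epsilon_\sigma$. We map $\Lambda'$ to $\Lambda$ by $\epsilon_\sigma\mapsto\sigma/\gcd(\sigma)$. Property (H2) still holds: the geometric factors of a simple object $c$ over $K$ all have the same dimension vector $\sigma$, so its class is $\gcd(\dim c)\,\epsilon_\sigma$. The coordinates on $\Lambda'$ are weights, and their sum is at most $\omega_0$.

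For a space $X$ built from $\FB$, let $X'$ be built in the same way, with the same slope, from $\FB^{op}$. The two categories have the same form $\chi$, which is negative on all pairs of non-zero positive classes. So no term of Lemma \ref{dec} has to be omitted, and the relations of Proposition \ref{key} have the same coefficients for both categories. Moreover the numbers (\ref{drop}) are positive for $v',v''\ne0$. Hence the monomials with several factors in a relation $\equiv_e$ have $j+e(M)<e$.

We claim that for positive $v\in\Lambda'$ and generic $\mu$,
\begin{equation}\label{claim}\BL^jH^\mu(v)\sim_{D(v)}\BL^jH^\mu(v)'\qquad\text{for }0\le j\le D(v)-e(H^\mu(v)).\end{equation}
Applied to $-\mu$, this is the same statement for $H^{\mu\vee}(v)$. We use induction on $|v|$. Let $l$ be the divisibility of $v$ in $\Lambda'$, and put $H=H^\mu(v)$ and $w=\omega_0(v)$. Then $l\le w$ and $n(v)\ge w^2$.

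If $v$ is the class of a simple object, then (\ref{dual}) reads
\[\BL^{l-1}H\approx Y_1\approx\BL^{l-1}H',\qquad\BL^lH\approx H+Y_0,\qquad\BL^lH'\approx H'+Y_0.\]
This gives (\ref{claim}) for $j\ge l-1$. For $j\le l-2$ it gives $\BL^jH+\BL^jY_0\approx\BL^jH'+\BL^jY_0$. Here $\dim\BL^jY_0\le n(v)+3l-2<D(v)$, so (\ref{claim}) holds as well.

Otherwise every object of class $v$ is an extension of two non-zero objects. As $\chi<0$, the stack of these objects has dimension less than $n(v)$. So all varieties in Proposition \ref{key} have dimension less than $D(v)$ after multiplication by any power of $\BL$ which keeps the nominal dimension at most $D(v)$. We may therefore compute in the group generated by the varieties of dimension less than $D(v)$, modulo $\sim_{D(v)}$.

Let $M$ be a monomial of class $v$ with several factors, and let $j+e(M)\le D(v)$. For each of its classes $v_i$ we have $D(v_i)+\sum_{i'\ne i}2n(v_{i'})\le D(v)$. By induction, replacing a factor by its primed version does not change $\BL^jM$ in our group. So these monomials cancel when we subtract the relations for $\FB^{op}$ from those for $\FB$.

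Let $\omega$ be a coordinate with $R=\omega(v)\ge1$, and put $\delta=H_\omega(v)-H_\omega(v)'$. Since $H_\omega'=H_\omega^\vee$, Proposition \ref{key}(ii) gives
\[\BL^j\delta=0\ \text{ for }R-1\le j\le D(v)-n(v)-R,\qquad \BL^j\delta=\BL^{j+R}\delta\ \text{ for }j\le D(v)-n(v)-2R.\]
As $3R-4\le w^2$, it follows that $\BL^j\delta=0$ for all $j\le D(v)-n(v)-R$. By Proposition \ref{key}(i), $\BL^j[R/l]_l(H-H')=0$ in the same range. The numbers $R/l$ have greatest common divisor $1$, and any two of them add up to at most $w/l$. So Lemma \ref{euclid} yields (\ref{claim}).

Finally let $\FC\subset\FB$ be the category of semistable objects of slope $0$ on the $+$ side, with classes in $\Lambda'$. Let $\omega$ be the multiplicity of $\beta$, which is a weight on $\FC$. Then $H^+$ is the sum of the spaces $H_\omega(v)$ of $\FC$ over all $v\in\Lambda'$ above $u$, and $H^{-\vee}$ is the sum of the $H_\omega(v)'$. If $v$ is the class of a simple object of $\FB$, then (\ref{claim}) compares the two terms directly. Otherwise we apply Proposition \ref{key}(i) to $\FC$ with a generic slope. Its monomials are those of $\FB$ for a generic perturbation of the $+$ slope. So (\ref{claim}) and the cancellation above give $\BL^jH_\omega(v)\sim_D\BL^jH_\omega(v)'$.
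\end{proof}

\begin{lemma}\label{wallC} If the wall is not negative, then $H^\pm$ and $H^{\pm\vee}$ are tame.
\end{lemma}
\begin{proof} By duality we may assume $\chi(u,S)>0$ for a simple object $S$. Then $S$ is real, since otherwise $\chi(c,S)\le0$ for all simple $c$. Its class is not a non-negative combination of the classes of the other simple objects. So these all lie strictly on one side of the line spanned by $S$, and $S$ has extremal slope. Every object of class $u$ has $S$ as a quotient. Hence the side on which $S$ has minimal slope is empty. We call it the $-$ side, and we may assume that the $+$ side has a semistable object of class $u$.

Write $\Lambda=\BZ S\oplus\BZ\gamma$ with $\chi(\gamma,S)=0$, and $v=x(v)S+y(v)\gamma$. We choose the sign of $\gamma$ so that $y>0$ on the simple objects other than $S$. Put $b=n(\gamma)$, $h=-\chi(S,\gamma)$ and $z=hy-x$. Then
\[x(v)=\chi(v,S),\qquad z(v)=-\chi(S,v),\qquad n(v)=b\,y(v)^2+x(v)z(v).\]
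A semistable object which is not a sum of copies of $S$ has $z\ge0$ on the $+$ side and $x\le0$ on the $-$ side. Let $x_0,y_0,z_0$ be the values on $u$. We have $x_0>0$ and $z_0\ge0$, so $h>0$.

A simple object $c\neq S$ has $x(c)\le0$. If $x(c)<0$, then $n(c)\ge-1$ gives
\begin{equation}\label{cone} h\,|x(c)|\le b\,y(c).\end{equation}
So for $b\le0$ all these $c$ have $x(c)=0$, and $\Ext^1(c,S)=0$. They generate a category $\FC$ with classes in $\BN\gamma$. In this situation an object of $\FB$ is the same as an object $N\in\FC$ with a linear map $W\to G(N)$, where $G=\Ext^1(S,-)$ is exact of weight $h$.

\smallskip\noindent\emph{The case $b<0$.} Here $\FC$ has a single, real, simple object, and $b=-1$. Thus $\FB$ is the category of representations of the Kronecker quiver with $h$ arrows, and $n=hx_0y_0-x_0^2-y_0^2$. As $n\geq0$ we have $h\ge2$.

Suppose that $2x_0>hy_0$ or $2y_0>hx_0$. A reflection functor \cite{BGP} identifies the semistable objects on the ray of $u$ with those on the ray of a smaller dimension vector, with the same $n$ and $m$. Kronecker representations are graded modules concentrated in degrees $0$ and $1$, so we are done by induction.

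Otherwise we use the weights $x$ and $y$. If $h=2$, then $x(\beta)=1$ and $n(\cdot)\le0$ on $\Lambda$. If $h\ge3$, then $n\ge x_0y_0/2$ and Lemma \ref{hodge} applies. In that case either $x_0$ or $y_0$ is $1$, or $x_0+y_0-2\le x_0y_0/2\le n$. So we always have small weights, and Lemma \ref{crit} and its dual finish this case.

\smallskip\noindent\emph{The case $b=0$ and $z_0\le1$.} If $z_0=0$, an object on the ray of $u$ is semistable exactly if $W\to G(N)$ is bijective. These objects form a category equivalent to $\FC$, and we are done by induction.

If $z_0=1$, then $m=1$ and $n=hy_0-1>0$. Semistability means that $W$ is a hyperplane in $G(N)$ containing no $G(N')$ with $0\ne N'\subset N$. So $H^+$ is the space $H^\vee_h(y_0\gamma)$ of $\FC$, of nominal dimension $n+1$. It is expressible by monomials with $\nu=0$. Hence it is tame by Lemma \ref{mono}, and so is $H^{+\vee}$ by Lemma \ref{swap}.

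\smallskip\noindent\emph{The remaining cases.} Now $b\ge0$ and $n>0$. By Lemma \ref{swap} it suffices to verify the hypotheses of Lemma \ref{crit}. By (\ref{cone}) the forms $y$ and $x+by$ are weights, and they are a basis of the dual lattice. If $z_0=0$ or $y_0=1$, then $y(\beta)=1$ and we use $y$ alone. Otherwise we use both. Condition (\ref{small}) then holds, because
\begin{align*}
y_0+x_0+by_0&\le by_0^2+x_0z_0=n&&\text{if }b\ge1,\\
y_0+x_0-1\le2x_0+z_0-1&\le x_0z_0+3=n+3&&\text{if }b=0\text{ and }z_0\ge2.
\end{align*}
Let $\omega$ be one of the weights used. Then $\omega(S)\le1$, with equality only if $z_0\ge1$.

It remains to bound $\nu(M)$. Factors whose class is a multiple of $S$ do not contribute. On the $-$ side all other factors have $n(v_i)\le b\,y(v_i)^2$, so $\nu(M)\le by_0^2\le n$.

On the $+$ side, let $v^*$ be the total class of the other factors. The slope $t$ of $S$ is the last one crossed in the proof of Proposition \ref{key}. At this slope a non-empty $X^{t0}(v')$ has $x(v')\le\omega(S)$, since $\omega-\chi(v',\cdot)$ is a weight on $\FB_t$. Therefore $v^*=u$ or $x(v^*)\le\omega(S)$.

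Let $(x_+,y_+,z_+)$ be the total of the factors with $x>0$ other than multiples of $S$, and let $(-x_-,y_-,z_-)$ be the total of those with $x\le0$. All these factors have $z\geq0$, so
\[\nu(M)\le b(y_+^2+y_-^2)+x_+z_+.\]
We have $z_+\le hy_+$, and $hx_-\le by_-$ by (\ref{cone}). Hence $x_-z_+\le by_+y_-$. Since $x_+=x(v^*)+x_-$ and $z_+\le z(v^*)$, it follows that
\[\nu(M)\le by_0^2+\max(x(v^*),0)\,z(v^*).\]
The right-hand side is at most $n$ if $v^*=u$ or $x(v^*)\le0$. In the remaining case $x(v^*)=1$ and $z_0\ge1$, so $z(v^*)=x_0+z_0-1\le x_0z_0$. Thus $\nu(M)\le n$ again.
\end{proof}

Lemmas \ref{wallA}, \ref{wallB} and \ref{wallC}, together with their duals, show that tameness of both spaces passes through every wall. Starting from the empty chamber we obtain Theorem \ref{tame}.

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}] Submodules of a $\Pi^\lambda$-module have dimension vectors orthogonal to $\lambda$. So we may perturb and rescale $\theta$, without changing the variety, until $(\theta,0)$ is generic. By Lemma \ref{deform} it is then enough to treat $X=\FM_{\theta,0}(\alpha)$.

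For the vectors $u$ in Proposition \ref{bb} we have $D(u)\le2d$. By Theorem \ref{tame} each $F(u)$ is $2d$-tame, so $X$ has level $2d$. In particular the classes $[F(u)]$ and $P=[X]$ lie in $\BZ[\BL]$. As $F(u)$ is smooth and projective, the coefficients of its class are its even Betti numbers. Hence $P\in\BN[\BL]$, and
\[X+R+Z\approx P+R+Z\]
for some $R\in\BN[\BL]$ of degree at most $2d$ and some $Z$ with $\dim Z<2d$. If $X$ is non-empty, then $P$ has degree $2d$, and repeated use of Lemma \ref{cancel} gives $X\approx P$. If $X$ is empty, then $P=0$.

By Lemma \ref{deform} we also have $X\approx\FM_{\theta,\theta}(\alpha)$. In large characteristic this variety has $q^dA_\alpha(q)$ points over $\mathbb F_q$ by \cite[Proposition 2.2.1]{CV}, whose proof does not use the absence of loops. Katz's theorem \cite[Appendix]{HR} identifies the counting polynomial with the $E$-polynomial, so $P=\BL^dA_\alpha(\BL)$. The corollary is the case $\alpha=(\mathbf v,1)$, since $\BZ[\BL]\to\mathscr M$ is injective.
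\end{proof}

\end{document}
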